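\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\id}{\mathrm{id}}

\title[Ground State Phase Diagrams]{Ground State Phase Diagrams of Quantum Lattice Systems.
The Gibbs Phase Rule for Coexisting Gapped Phases.}
\author{Claude}
\date{Autonomous unpublished manuscript}

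\begin{document}

\begin{abstract}
We determine the ground state phase diagram near a quantum spin Hamiltonian with finitely many
gapped translation invariant ground states, for arbitrary weak short-range periodic perturbations
and in any dimension. The unperturbed states may be topologically ordered, they need not be related
by a symmetry, and the Hamiltonian need not be frustration-free. Besides the gap we assume only a
Peierls condition, which is equivalent to stability under those perturbations that annihilate the
unperturbed states. We prove the Gibbs phase rule: each pure periodic ground state of the perturbed
model is automorphically equivalent to one of the original states, its gap stays open up to and
including the transition, and $k$ phases coexist on a smooth manifold of codimension $k-1$. This
extends the zero temperature part of Pirogov-Sinai theory beyond classical reference states. For
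frustration-free models the Peierls condition follows from local gaps and local topological quantum
order with $N$ phases. As an application we find the complete phase diagram of Kitaev's quantum
double model in an electric field, for every sufficiently large finite group. There is exactly one
transition, it is of first order, and the gap never closes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Stability of the ground state phase diagram}

This paper concerns quantum spin Hamiltonians on $\bZ^\nu$ given by
\[
H(V)=\sum_{x\in\bZ^\nu}T_x(h)+\sum_{x\in\bZ^\nu}T_x(V),
\]
where $T_x$ is the translation by $x$. The unperturbed model has finitely many pure translation
invariant ground states $\omega_1,\dots,\omega_N$, each with a spectral gap, and $V$ is small and of
short range. We want to find all periodic ground states of $H(V)$, to bound their gaps, and to
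describe the set of $V$ for which a given collection of phases survives. Thermodynamics predicts the
answer. Each phase should have an energy density $e_i(V)$, the phases of lowest energy should be the
ground states, and $k$ of them should coexist on a surface of codimension $k-1$. This is the
\emph{Gibbs phase rule}.

Two theories answer parts of this question. Pirogov-Sinai theory \cite{PS,Zah} proves the phase rule
for classical lattice models that satisfy the Peierls condition. It was extended to weak quantum
perturbations of such models by Borgs, Koteck\'y and Ueltschi \cite{BKU} and by Datta, Fern\'andez,
Fr\"ohlich and Rey-Bellet \cite{DFF,DFFR}. See also the earlier work \cite{KT}. The method is a
contour expansion in a basis in which the reference ground states are product configurations. It
therefore does not apply to topologically ordered phases.

The second theory is the stability theory of Bravyi, Hastings and Michalakis \cite{BHM,BH} and of
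Michalakis and Zwolak \cite{MZ}. It applies to frustration-free models with local topological quantum
order (LTQO), however entangled their ground states are. Nachtergaele, Sims and Young carried it over
to the thermodynamic limit \cite{NSY2,NSY3} and to models with several phases \cite[Section 8]{NSY2}.
In their theorem on several phases, a symmetry permutes the phases transitively and the perturbation
must respect it. Yarotsky's earlier theorem on the AKLT chain \cite{Yar} concerns a single phase. In
all these cases no phase gains energy relative to another.

Without the symmetry, some of the $\omega_i$ become false vacua. Yin and Lucas showed that such
states are long-lived \cite{YL1}. They also proved symmetry breaking for quantum perturbations of
gapless classical magnets, under what they call a quantum Peierls condition \cite{YL2}, which is a
different condition from the one used here. We know of no earlier proof of the phase rule for general
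entangled reference states.

\subsection{The strategy and main results}

Normalize $h$ so that the ground state energy density is zero. Call a self-adjoint observable $W$
\emph{inert} if it annihilates each of the $N$ ground state vectors. Our \emph{Peierls condition}
(Assumption \ref{ass}) is the bound
\[
|\psi(W)|\le C_0\|W\|_{\mu_0}\,\psi(h)
\]
for all inert $W$ and all translation invariant states $\psi$. The norm measures the size and decay
of $W$. For classical spins the bound expresses that the density of local patterns absent from the
ground states is controlled by the excess energy density. In general it says precisely that the
$\omega_i$ remain ground states when a small inert term is added to $h$. It is thus the special case
of stability in which the perturbation does not act on the phases. Our main result is that this
special case implies the general one. For all small $V$, of finite range or with decay at least as
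fast as $\exp(-\mu\log^2r)$ for a suitable $\mu$, we prove the following.
\begin{enumerate}
\item[(i)] Each pure periodic ground state of $H(V)$ has the form $\omega_i\circ\alpha$, where
$\alpha$ is a quasi-local automorphism close to the identity. Its gap is bounded below uniformly in
$V$, also on the transition surfaces (Theorem \ref{thm:gs}).
\item[(ii)] The phase diagram is a bi-Lipschitz image of the one given by first order perturbation
theory. Each set of $k$ phases coexists on a $C^\infty$ manifold of codimension $k-1$
(Theorem \ref{thm:gibbs}).
\item[(iii)] $H(V)$ satisfies the Peierls condition again, so the hypothesis is an open condition
(Theorem \ref{thm:gs}).
\end{enumerate}
Frustration-freeness is not assumed, even for $N=1$. When it does hold, local gaps and the
$N$-phase LTQO condition of \cite{NSY2} imply the Peierls condition, with no symmetry
(Proposition \ref{prop:FF}). We use this to find the whole phase diagram of the quantum double model
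of a large finite group in an electric field (Theorem \ref{thm:gauge}).

The obstacle to the strategy of \cite{BHM,MZ,NSY2} is that the spectral flow follows a state only
while it is a gapped ground state. If a phase lies higher than another by an energy density $m>0$,
large droplets of the other phase lower its energy, and it is not a ground state. Nevertheless it
must be controlled to an accuracy better than $m$, since otherwise droplets of it might close the gap
of the true ground state. The number $m$ is not known in advance and can be arbitrarily small.

We use a Newton iteration that decides the fate of each phase at the accuracy where the question can
first be answered. The gap provides quasi-local order parameters $\chi_i\ge0$ that act on the ground
state vectors exactly as the indicator functions of the phases (Section \ref{sec:order}). At step $n$
the transformed Hamiltonian is in normal form up to an error $\epsilon_n$. Phases whose energies are
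within $\epsilon_n^{1/2}$ of the lowest are treated as coexisting, and one conjugation improves the
normal form for all of them at once. A phase that lies higher is given up. Its energy term
$m_i\chi_i$ is then large enough to dominate all later errors in that phase. The outcome
(Theorem \ref{thm:normal}) is an automorphism $\alpha$ after which the perturbed energy density is
comparable, in every translation invariant state, to
\[
h+\sum_{i\notin Q}m_i\chi_i,\qquad m_i>0 .
\]
The ground states and their gaps can be read off from this, and the geometry of the phase diagram
follows from concavity of the ground state energy.

Several ingredients have known origins. Iterated conjugations were used for classical reference
models in \cite{DFFR} and for commuting projections in \cite{BHM}. The integral operators that solve
the linearized equation are due to Hastings \cite{Has,HW,BMNS}. Keeping a phase until the scale at
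which it becomes unstable is the idea behind Zahradn\'{\i}k's version of Pirogov-Sinai theory
\cite{Zah}.

The results have limits. They concern zero temperature, while Pirogov-Sinai theory also covers low
positive temperatures. They are stated for periodic perturbations of the infinite system, so they do
not contain the finite-volume and inhomogeneous results of \cite{NSY2}. Non-periodic ground states,
such as interfaces and anyons, are not classified.

\subsection{Summaries of the sections}

\begin{description}
\item[Section \ref{sec:setup}] We fix the spaces of observables, state the quasi-locality bounds,
recall the variational characterization of ground states, and formulate the Peierls condition.
\item[Section \ref{sec:order}] We construct the order parameters and prove a relative bound for
observables that annihilate only some of the phases.
\item[Section \ref{sec:normal}] We carry out the iteration.
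\item[Section \ref{sec:diagram}] We derive the ground states, the phase rule, and the stability of
symmetry breaking.
\item[Section \ref{sec:examples}] We deduce the Peierls condition from LTQO, list classes of
examples, and treat the quantum double model.
\item[Appendix \ref{app}] We prove the quasi-locality bounds.
\end{description}

\section{General framework and auxiliary results}\label{sec:setup}

\subsection{Quantum spin systems}

Every site of $\bZ^\nu$, $\nu\ge1$, carries a copy of the same finite-dimensional Hilbert space. We
write $\cA_X$ for the observables supported in $X$ and $\cA$ for the quasi-local algebra. Let
$b(r)=\{x:|x|_\infty\le r\}$, and let $\Pi_r$ be the normalized partial trace onto $\cA_{b(r)}$. For
$\mu>0$ put
\[
F_\mu(r)=e^{-\mu\log^2(1+r)},\qquad
\|A\|_\mu=\|A\|+\sup_{r\ge0}\frac{\|A-\Pi_rA\|}{F_\mu(r)} .
\]
The elements of finite norm form a Banach space $\cA_\mu$, and
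$\|AB\|_\mu\le2\|A\|_\mu\|B\|_\mu$. If $A\in\cA_\mu$, then $\Pi_rA\to A$ in $\cA_{\mu'}$ for
$\mu'<\mu$. Stretched exponential decay is faster than every $F_\mu$. We use $F_\mu$ because the
operations below lower $\mu$ by an amount that can be made as small as we please.

A \emph{density} is a self-adjoint element $g$ of some $\cA_\mu$. It stands for the Hamiltonian
$\sum_xT_x(g)$ and defines the derivation
\[
\delta_g(A)=\sum_{x\in\bZ^\nu}[T_x(g),A].
\]
The dynamics $\tau^g_t=e^{it\delta_g}$ exists, commutes with translations, and has the local
observables as a core \cite{NSY1}. By Lemma \ref{lem:ql}(i) below, every $\cA_\mu$ lies in the domain
of its generator.

Let $\cS$ be the set of translation invariant states. We write $A\simeq B$ if $\psi(A)=\psi(B)$ for
all $\psi\in\cS$. Automorphisms that commute with translations preserve this relation, and a change of
the summation variable gives
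\begin{equation}\label{antisym}
\delta_f(g)\simeq-\delta_g(f).
\end{equation}

A state $\omega$ is a \emph{ground state of $g$} if $\omega(A^*\delta_g(A))\ge0$ for all local $A$.
It \emph{has gap $\gamma>0$ for $g$} if
\begin{equation}\label{gap}
\omega(A^*\delta_g(A))\ge\gamma\bigl(\omega(A^*A)-|\omega(A)|^2\bigr)
\end{equation}
for all local $A$, and hence by continuity for all $A\in\cA_\mu$. Equivalently, in the GNS
representation $(\pi,\Omega)$ the Hamiltonian is non-negative, has kernel $\mathbb C\Omega$, and has
no spectrum in $(0,\gamma)$. Such a state is pure. A state is \emph{periodic} if it is invariant
under a subgroup of translations of finite index.

We use two standard facts \cite{BR}. Distinct pure states in $\cS$ have inequivalent GNS
representations, and so they are linearly independent. A state that is bounded above by a multiple of
the sum of finitely many of them is a convex combination of them.

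\subsection{Quasi-locality and weighted integral operators}

The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:ql}
Let $0<\mu_-<\mu_+$ and $M\ge1$. There is a constant $C$, depending only on $\nu$, $\mu_\pm$ and $M$,
such that the following holds with $\Theta(\Delta)=C\exp(C\Delta^{-3})$ whenever
$\mu_-\le\mu-\Delta<\mu\le\mu_+$.
\begin{enumerate}
\item[(i)] $\sum_x\|[T_x(g),A]\|\le C\|g\|_\mu\|A\|_\mu$ and
$\|\delta_g(A)\|_{\mu-\Delta}\le\Theta(\Delta)\|g\|_\mu\|A\|_\mu$.
\item[(ii)] If $\|g\|_\mu\le M$, then
$\|\tau^g_t(A)\|_{\mu-\Delta}\le\Theta(\Delta)e^{C|t|^{1/3}}\|A\|_\mu$. The same bound holds for a
product $\tau^{g_1}_{t_1}\cdots\tau^{g_n}_{t_n}$ with all $\|g_j\|_\mu\le M$ and $t=\sum_j|t_j|$.
\end{enumerate}
\end{lemma}

We let the constant in $\Theta$ increase from line to line. Since
$\tau^s_t(A)-A=\int_0^t\tau^s_u(i\delta_s(A))\,du$, the lemma gives
\begin{equation}\label{nearid}
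\|\tau^s_t(A)-A\|_{\mu-\Delta}\le\Theta(\Delta)\|s\|_\mu\|A\|_\mu
\qquad(|t|\le1,\ \|s\|_\mu\le M).
\end{equation}

Given $\gamma>0$, fix a real even function $w$ with $\int w=1$, with Fourier transform supported in
$[-\gamma/2,\gamma/2]$, and with $|w(t)|\le Ce^{-|t|^{1/2}}$. Such a function is constructed in
\cite{BMNS}. Define
\[
\cF_g(A)=\int w(t)\,\tau^g_t(A)\,dt,\qquad
\cG_g(A)=\int w(t)\int_0^t\tau^g_u(A)\,du\,dt .
\]
Both maps preserve self-adjointness, and
\begin{equation}\label{homol}
i\delta_g(\cG_g(A))=\cF_g(A)-A .
\end{equation}
For $\|g\|_\mu\le M$, Lemma \ref{lem:ql}(ii) shows that
\begin{equation}\label{FGbound}
\|\cF_g(A)\|_{\mu-\Delta}+\|\cG_g(A)\|_{\mu-\Delta}\le\Theta(\Delta)\|A\|_\mu ,
\end{equation}
where the constant now also depends on $w$. If $\omega$ has a gap larger than $\gamma/2$ for $g$, the
spectral theorem gives
\begin{equation}\label{filter}
\pi(\cF_g(A))\Omega=\omega(A)\Omega .
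\end{equation}

\subsection{Ground states and energy densities}

Part (i) of the following lemma is due to Bratteli, Kishimoto and Robinson \cite{BKR}. We include the
proof for our class of densities. Part (ii) allows us to prove gap estimates by comparing energy
densities.

\begin{lemma}\label{lem:var}
Let $g$ and $h$ be densities.
\begin{enumerate}
\item[(i)] A state in $\cS$ is a ground state of $g$ if and only if it minimizes $\psi(g)$ over
$\psi\in\cS$. The translation average of a periodic ground state is a minimizer.
\item[(ii)] If $\omega\in\cS$ has gap $\gamma$ for $h$ and is a minimizer for $g-ch$, where $c>0$,
then $\omega$ has gap $c\gamma$ for $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a local channel $\cE(A)=\sum_aK_a^*AK_a$, with $\sum_aK_a^*K_a=1$, the change in energy is
\[
d(\cE)=\sum_x\psi\bigl(\cE(T_x(g))-T_x(g)\bigr)=\sum_a\psi(K_a^*\delta_g(K_a)).
\]
If $\psi$ is a periodic ground state, with average $\bar\psi$, then $d(\cE)\ge0$. Let $\cE$ replace
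the state in $b(r)$ by the restriction of some $\psi'\in\cS$. Then
$d(\cE)=|b(r)|(\psi'(g)-\bar\psi(g))+O(r^{\nu-1})$, so $\psi'(g)\ge\bar\psi(g)$.

Conversely, let $\psi\in\cS$ be a minimizer. Apply $\cE$ at every point of $L\bZ^\nu$ and average over
translations. The energy density changes by $L^{-\nu}(d(\cE)+o(1))$ as $L\to\infty$, so $d(\cE)\ge0$.
Take for $\cE$ the conjugation by $e^{itA}$, with $A=A^*$ local, and differentiate at $t=0$. This gives
$\psi\circ\delta_g=0$ on local observables, so that $\psi(A^*\delta_g(A))$ is real for all local $A$.
Next take the semigroup generated by $B\mapsto A^*[B,A]+[A^*,B]A$. Differentiation gives
$\psi(A^*\delta_g(A))\ge0$.

For (ii), part (i) shows that $\omega(A^*\delta_g(A))\ge c\,\omega(A^*\delta_h(A))$.
\end{proof}

\subsection{The Peierls condition}

Fix $0<\mu_0<\mu_1$ and distinct states $\omega_1,\dots,\omega_N\in\cS$, with GNS representations
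$(\pi_i,\Omega_i)$. For $Q\subset\{1,\dots,N\}$ let
\[
\cK_Q=\{W=W^*\in\cA_{\mu_0}:\pi_i(W)\Omega_i=0\text{ for all }i\in Q\}.
\]
We write $\cK$ for $\cK_{\{1,\dots,N\}}$, the space of inert observables.

\begin{assumption}\label{ass}
The density $h\in\cA_{\mu_1}$ satisfies $\omega_i(h)=0$ for all $i$, and the following hold.
\begin{enumerate}
\item[(i)] \emph{Gap.} Each $\omega_i$ has gap $\gamma>0$ for $h$.
\item[(ii)] \emph{Peierls condition.} There is a constant $C_0$ such that
\begin{equation}\label{peierls}
|\psi(W)|\le C_0\|W\|_{\mu_0}\,\psi(h)\qquad\text{for all }W\in\cK,\ \psi\in\cS .
\end{equation}
\end{enumerate}
\end{assumption}

By Lemma \ref{lem:var}, the condition $\omega_i(h)=0$ is only a normalization, and $\psi(h)\ge0$ for
all $\psi\in\cS$. Periodic phases and periodic perturbations are included by enlarging the unit cell.

\begin{remk}\label{rem:peierls}
Lemma \ref{lem:var} has two further consequences.
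\begin{enumerate}
\item[(a)] The bound \eqref{peierls} holds if and only if the $\omega_i$ are ground states of $h+W$
for all $W\in\cK$ with $\|W\|_{\mu_0}\le1/C_0$. In this sense it is necessary for stability. Already
for classical models it does not follow from having finitely many periodic ground states \cite{Pech}.
\item[(b)] Let $h$ satisfy Assumption \ref{ass}. Suppose that $h'\in\cA_{\mu_1}$ satisfies
$\omega_i(h')=0$ for all $i$ and $\psi(h')\ge c\,\psi(h)$ for all $\psi\in\cS$, with $c>0$. Then $h'$
satisfies the assumption with constants $c\gamma$ and $C_0/c$.
\end{enumerate}
\end{remk}

Assumption \ref{ass} is in force throughout Sections \ref{sec:order}--\ref{sec:diagram}. By linear
independence we can fix local self-adjoint observables $a_1,\dots,a_N$ with
$\omega_j(a_i)=\delta_{ij}$. Unless stated otherwise, constants depend only on $\nu$, $N$, $\mu_0$,
$\mu_1$, $\gamma$, $C_0$ and on upper bounds for $\|h\|_{\mu_1}$ and $\|a_i\|_{\mu_1}$. In particular,
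they do not depend on the dimension of the spins.

\section{Order parameters and conditions for relative boundedness}\label{sec:order}

The observables $a_i$ distinguish the phases only in expectation. The gap turns them into order
parameters that do not fluctuate. Define
\[
\chi_i=\cF_h(a_i)^2 .
\]
By \eqref{FGbound} and \eqref{filter}, $\chi_i$ belongs to $\cA_\mu$ for all $\mu<\mu_1$, and
\begin{equation}\label{chi}
\chi_i\ge0,\qquad \pi_j(\chi_i)\Omega_j=\delta_{ij}\Omega_j .
\end{equation}

\begin{lemma}\label{lem:complete}
If $\psi\in\cS$ and $\psi(h)=0$, then $\psi=\sum_i\psi(\chi_i)\,\omega_i$.
\end{lemma}

\begin{proof}
Let $A$ be local and self-adjoint. By \eqref{filter} and \eqref{chi}, the observable
$\cF_h(A)-\sum_i\omega_i(A)\chi_i$ is inert, so by \eqref{peierls} its expectation in $\psi$ vanishes.
Since $\psi$ is a ground state of $h$, it is invariant under $\tau^h$. Hence
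$\psi(\cF_h(A))=\psi(A)$.
\end{proof}

The next estimate handles observables that still act on some of the phases. The cost is the volume
fraction of those phases.

\begin{lemma}\label{lem:relative}
There is a constant $C$ such that for all $Q$, all $W\in\cK_Q$ and all $\psi\in\cS$,
\[
|\psi(W)|\le C\|W\|_{\mu_0}\Bigl(\psi(h)+\sum_{i\notin Q}\psi(\chi_i)\Bigr).
\]
\end{lemma}

\begin{proof}
We may assume $\|W\|_{\mu_0}=1$. Put $\chi=\sum_{i\notin Q}\chi_i$ and $B=W(1-\chi)$. Then
$\pi_j(B)\Omega_j=0$ for every $j$: for $j\in Q$ because $W\in\cK_Q$, and for $j\notin Q$ by
\eqref{chi}. Therefore $(1-\chi)B$ and $B^*B$ belong to $\cK$, and their norms in $\cA_{\mu_0}$ are
bounded by a constant. We have
\[
W=(1-\chi)B+(\chi B+B^*\chi)+\chi W\chi .
\]
Now use $\pm(\chi B+B^*\chi)\le\chi^2+B^*B$ and $\pm\chi W\chi\le\chi^2\le\|\chi\|\chi$, and apply
\eqref{peierls} to $(1-\chi)B$ and to $B^*B$.
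\end{proof}

\section{A normal form for the perturbed Hamiltonian}\label{sec:normal}

\subsection{Introduction}

The goal of this section is the following theorem, on which all later results rest. We put
$\mu_*=(\mu_0+\mu_1)/2$.

\begin{thm}\label{thm:normal}
For every $\eta\in(0,1/4]$ there is $\epsilon_*>0$ with the following property. Let $V$ be a density
with $\epsilon:=\|V\|_{\mu_1}\le\epsilon_*$. Then there are a non-empty set $Q\subset\{1,\dots,N\}$,
numbers $m_i>0$ for $i\notin Q$, a real number $c$, and an automorphism $\alpha$ commuting with
translations, such that
\begin{equation}\label{normal}
\bigl|\psi(\alpha(h+V))-c-\psi(\bar h)\bigr|\le\eta\,\psi(\bar h)\quad\text{for all }\psi\in\cS,
\qquad\text{where }\bar h=h+\sum_{i\notin Q}m_i\chi_i .
\end{equation}
The automorphism is generated by a time-dependent density $s(u)$ with
$\int\|s(u)\|_{\mu_*}du\le C\epsilon$. It is bounded from $\cA_\mu$ to $\cA_{\mu'}$ for
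$\mu'<\mu\le\mu_*$, and for every $\mu>0$,
\begin{equation}\label{firstorder}
\bigl\|\alpha(A)-A+i\delta_{\cG_h(V)}(A)\bigr\|\le C_\mu\,\epsilon^{4/3}\|A\|_\mu .
\end{equation}
\end{thm}

\subsection{The iteration}

Set
\[
\epsilon_n=\epsilon^{(4/3)^n},\qquad \lambda_n=\mu_*+\frac{\mu_1-\mu_*}{n+2},\qquad
M=1+\|h\|_{\mu_1}+\sum_i\|\chi_i\|_{\lambda_0}.
\]
In step $n$ the decay index is lowered from $\lambda_n$ to $\lambda_{n+1}$ in two equal parts. With
$M$ as above, every product of constants from \eqref{nearid} and \eqref{FGbound} that occurs in that
step is at most $\Theta_n=\exp(C(n+2)^6)$, for a fixed $C$. Since $\epsilon_n$ decreases doubly
exponentially, we can choose $\epsilon_*$ so small that
\begin{equation}\label{small}
\Theta_n\le\epsilon_n^{-1/6}\ \text{ for all }n,\qquad
C'\sum_{n\ge0}\Theta_n\epsilon_n^{1/2}\le\eta ,
\end{equation}
where $C'\ge1$ is the constant of Lemma \ref{lem:relative}.

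We construct automorphisms $\alpha_n$ commuting with translations, a decreasing sequence of non-empty
sets $Q_n$, real numbers $c_n$ and $m_{n,i}$, and densities $v_n$ and $W_n$. They satisfy
\begin{equation}\label{stepn}
\alpha_n(h+V)\simeq c_n+g_n+Z_n+v_n ,
\end{equation}
where
\[
Z_n=\sum_{i\in Q_n}m_{n,i}\chi_i,\qquad
\bar h_n=h+\sum_{i\notin Q_n}m_{n,i}\chi_i,\qquad
g_n=\bar h_n+\sum_{l<n}W_l ,
\]
and the following conditions hold.
\begin{enumerate}
\item[(a)] $\|v_n\|_{\lambda_n}\le\epsilon_n$.
\item[(b)] For $i\in Q_n$ we have $0\le m_{n,i}\le\epsilon_n^{1/2}$, and
$\min_{i\in Q_n}m_{n,i}=0$.
\item[(c)] If $l\le n$ and $i\notin Q_l$, then $\epsilon_l^{1/2}<m_{l,i}=m_{n,i}\le1$.
\item[(d)] For $l<n$ we have $W_l\in\cK_{Q_l}$ and $\|W_l\|_{\lambda_{l+1}}\le\Theta_l\epsilon_l$.
\end{enumerate}
We start from $\alpha_0=\id$, $Q_0=\{1,\dots,N\}$, $c_0=m_{0,i}=0$ and $v_0=V$. The term $Z_n$ holds
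the energy differences that are still too small to be trusted. Leaving it out of $g_n$ makes all
phases in $Q_n$ exact gapped ground states of $g_n$, as we now show.

\begin{lemma}\label{lem:gn}
Conditions (c) and (d) imply that $\|g_n\|_{\lambda_n}\le M$, that
\begin{equation}\label{gn}
|\psi(g_n)-\psi(\bar h_n)|\le\eta\,\psi(\bar h_n)\qquad\text{for all }\psi\in\cS,
\end{equation}
and that $\omega_j$ has gap $(1-\eta)\gamma$ for $g_n$ whenever $j\in Q_n$.
\end{lemma}

\begin{proof}
The norm bound follows from \eqref{small}. For $l<n$, Lemma \ref{lem:relative} and (c) give
\[
|\psi(W_l)|\le C'\Theta_l\epsilon_l\Bigl(\psi(h)+\sum_{i\notin Q_l}\psi(\chi_i)\Bigr)
\le C'\Theta_l\epsilon_l^{1/2}\,\psi(\bar h_n).
\]
Summing over $l$ proves \eqref{gn}. It follows that $\psi(g_n-(1-\eta)h)\ge0$ for all $\psi\in\cS$.
For $j\in Q_n$ we have $\omega_j(\bar h_n)=0$, so equality holds for $\psi=\omega_j$. Now apply
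Lemma \ref{lem:var}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
\emph{The conjugation.} Suppose that step $n$ has been reached. Put
\[
s_n=-\cG_{g_n}(v_n),\qquad u_n=\cF_{g_n}(v_n),\qquad
\beta_t=\tau^{s_n}_t,\qquad \alpha_{n+1}=\beta_1\circ\alpha_n .
\]
By \eqref{FGbound}, the norms of $s_n$ and $u_n$ with index $(\lambda_n+\lambda_{n+1})/2$ are at most
$\Theta_n\epsilon_n$. By \eqref{antisym} and \eqref{homol},
\[
i\delta_{s_n}(g_n)\simeq-i\delta_{g_n}(s_n)=u_n-v_n .
\]
Hence $\beta_1(g_n)\simeq g_n+\int_0^1\beta_t(u_n-v_n)\,dt$, and \eqref{stepn} gives
\begin{equation}\label{afterconj}
\alpha_{n+1}(h+V)\simeq c_n+g_n+Z_n+u_n+v_{n+1},
\end{equation}
with
\[
v_{n+1}=(\beta_1-\id)(Z_n+v_n)+\int_0^1(\beta_t-\id)(u_n-v_n)\,dt .
\]
By (b), $\|Z_n\|_{\lambda_n}\le M\epsilon_n^{1/2}$. So \eqref{nearid} and \eqref{small} give
$\|v_{n+1}\|_{\lambda_{n+1}}\le\Theta_n\epsilon_n^{3/2}\le\epsilon_{n+1}$, which is (a).

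\emph{The new energies.} By Lemma \ref{lem:gn} and \eqref{filter},
$\pi_j(u_n)\Omega_j=\omega_j(v_n)\Omega_j$ for $j\in Q_n$. Let
\[
d=\min_{j\in Q_n}\bigl(m_{n,j}+\omega_j(v_n)\bigr),\qquad
W_n=u_n-d-\sum_{j\in Q_n}(\omega_j(v_n)-d)\chi_j .
\]
By (a) and (b), $|d|\le\epsilon_n$. By \eqref{chi}, $W_n\in\cK_{Q_n}$, and so (d) holds. Put
$c_{n+1}=c_n+d$. Define $m_{n+1,j}=m_{n,j}+\omega_j(v_n)-d$ for $j\in Q_n$, and
$m_{n+1,j}=m_{n,j}$ otherwise. Then
\[
Z_n+u_n=d+W_n+\sum_{j\in Q_n}m_{n+1,j}\chi_j .
\]
For $j\in Q_n$ the new numbers lie in $[0,\epsilon_n^{1/2}+2\epsilon_n]\subset[0,1]$, and one of them
is zero. So
\[
Q_{n+1}=\{j\in Q_n:m_{n+1,j}\le\epsilon_{n+1}^{1/2}\}
\]
is non-empty, and (b) and (c) hold at step $n+1$. Equation \eqref{afterconj} is now \eqref{stepn} at
step $n+1$.

\emph{The limit.} We have $\|s_0\|_{\mu_*}\le C\epsilon$ and
$\sum_{n\ge1}\|s_n\|_{\mu_*}\le C\epsilon^{4/3}$. Write each non-zero $s_n$ as a density of norm one in
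$\cA_{\mu_*}$ acting for the time $\|s_n\|_{\mu_*}$. Lemma \ref{lem:ql}(ii) then bounds $\alpha_n$ as a
map from $\cA_\mu$ to $\cA_{\mu'}$, for $\mu'<\mu\le\mu_*$, uniformly in $n$. By
Lemma \ref{lem:ql}(i), for every $\mu>0$,
\[
\|\alpha_{n+1}(A)-\alpha_n(A)\|+\|\alpha_{n+1}^{-1}(A)-\alpha_n^{-1}(A)\|
\le\|\delta_{s_n}(\alpha_n(A))\|+\|\delta_{s_n}(A)\|\le C_\mu\|s_n\|_{\mu_*}\|A\|_\mu .
\]
So $\alpha_n$ and $\alpha_n^{-1}$ converge strongly, and $\alpha=\lim_n\alpha_n$ is an automorphism
with the stated bounds. The same estimate gives
$\|\alpha(A)-\alpha_1(A)\|\le C_\mu\epsilon^{4/3}\|A\|_\mu$. Since $s_0=-\cG_h(V)$ and
\[
\|\alpha_1(A)-A-i\delta_{s_0}(A)\|\le\tfrac12\|\delta_{s_0}^2(A)\|\le C_\mu\epsilon^2\|A\|_\mu ,
\]
we obtain \eqref{firstorder}.

For large $n$ the set $Q_n$ equals a fixed non-empty set $Q$, and $\bar h_n$ equals a fixed $\bar h$
of the required form. The numbers $c_n$ converge, and $Z_n$ and $v_n$ tend to zero. Thus
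\eqref{normal} follows from \eqref{stepn} and \eqref{gn}.
\end{proof}

\section{The ground state phase diagram}\label{sec:diagram}

\subsection{Ground states and their spectral gaps}

Let $\cU$ be the open ball of radius $\epsilon$ about $0$ in the real Banach space of self-adjoint
elements of $\cA_{\mu_1}$. The ground state energy density is
\[
e(V)=\min_{\psi\in\cS}\psi(h+V).
\]

\begin{thm}\label{thm:gs}
Let Assumption \ref{ass} hold and let $\eta\in(0,1/4]$. If $\epsilon$ is small enough, then for each
$V\in\cU$ there are a non-empty set $Q(V)\subset\{1,\dots,N\}$ and states
$\omega_i^V=\omega_i\circ\alpha$, $i\in Q(V)$, with $\alpha$ as in Theorem \ref{thm:normal}, such that
the following hold.
\begin{enumerate}
\item[(i)] The periodic ground states of $h+V$ are exactly the convex combinations of the
$\omega_i^V$.
\item[(ii)] Each $\omega_i^V$ has gap $(1-\eta)\gamma$ for $h+V$, and
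\begin{equation}\label{close}
|\omega_i^V(A)-\omega_i(A)|\le C\|V\|_{\mu_1}\|A\|_{\mu_0}.
\end{equation}
\item[(iii)] The density $h+V-e(V)$ and the states $\omega_i^V$ satisfy Assumption \ref{ass}, with
$\mu_*$ in place of $\mu_0$ and with a constant $C_0$ that depends on $V$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $Q(V)=Q$ and $\alpha$ from Theorem \ref{thm:normal}. For $\psi\in\cS$ put
$\psi'=\psi\circ\alpha^{-1}$. Then \eqref{normal} reads
\begin{equation}\label{sandwich}
(1-\eta)\psi'(\bar h)\le\psi(h+V)-c\le(1+\eta)\psi'(\bar h).
\end{equation}
Hence $c=e(V)$, and $\psi$ is a minimizer if and only if $\psi'(\bar h)=0$. By
Lemma \ref{lem:complete}, this means that $\psi'$ is a convex combination of the $\omega_i$ with
$i\in Q$. With Lemma \ref{lem:var}(i), this proves (i) for translation invariant states. A periodic
ground state is bounded above by a multiple of its translation average, so it too is a convex
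combination of the pure states $\omega_i^V$.

By \eqref{normal}, each $\omega_i$ with $i\in Q$ is a minimizer for $\alpha(h+V)-(1-\eta)h$. By
Lemma \ref{lem:var}(ii), it has gap $(1-\eta)\gamma$ for $\alpha(h+V)$. Apply \eqref{gap} to
$\alpha(A)$, with $A$ local, and use $\delta_{\alpha(h+V)}(\alpha(A))=\alpha(\delta_{h+V}(A))$. This
gives the gap in (ii). The bound \eqref{close} follows from \eqref{firstorder}.

For (iii), let $W\in\cA_{\mu_*}$ be inert for the states $\omega_i^V$. Then $\alpha(W)\in\cK_Q$ and
$\|\alpha(W)\|_{\mu_0}\le C\|W\|_{\mu_*}$. All $m_i$ are positive, so Lemma \ref{lem:relative} gives
$|\psi(W)|=|\psi'(\alpha(W))|\le C_V\|W\|_{\mu_*}\psi'(\bar h)$. Now use \eqref{sandwich}.
\end{proof}

By (i), the $\omega_i^V$ are the pure periodic ground states of $h+V$. By \eqref{close},
$\omega_i^V(a_j)=\delta_{ij}+O(\epsilon)$. So for small $\epsilon$ the states and their labels do not
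depend on any choice made in the construction. The same relation shows that the expectation of $a_i$
jumps by almost one when phase $i$ gives way to another. All transitions in $\cU$ are therefore of
first order.

\subsection{The Gibbs phase rule}

For non-empty $Q\subset\{1,\dots,N\}$ let $\cM_Q=\{V\in\cU:Q(V)=Q\}$.

\begin{thm}\label{thm:gibbs}
Let Assumption \ref{ass} hold and let $\epsilon$ be small enough.
\begin{enumerate}
\item[(i)] There are functions $e_i:\cU\to\bR$ with $e_i(0)=0$, such that $V\mapsto e_i(V)-\omega_i(V)$
has Lipschitz constant at most $C\epsilon$, and
\[
e(V)=\min_ie_i(V),\qquad Q(V)=\{i:e_i(V)=e(V)\}.
\]
\item[(ii)] There is a bi-Lipschitz homeomorphism $\Xi$ from $\cU$ onto a neighborhood of $0$ such
that $Q(V)$ is the set of indices $i$ that minimize $\omega_i(\Xi(V))$.
\item[(iii)] Each $\cM_Q$ is a non-empty $C^\infty$ submanifold of codimension $|Q|-1$. Its tangent
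space at $V$ consists of those $U$ for which $\omega_i^V(U)$ is the same for all $i\in Q$. For
$i\in Q$ and local $A$, the function $V\mapsto\omega_i^V(A)$ is $C^\infty$ on $\cM_Q$, and its
derivative in the direction $U$ is
\begin{equation}\label{flow}
-i\,\omega_i^V\bigl(\delta_{\cG_{h+V}(U)}(A)\bigr).
\end{equation}
\end{enumerate}
\end{thm}

The description of the tangent space is the Clausius-Clapeyron relation, and \eqref{flow} is the
equation of the spectral flow.

\begin{proof}
Take $\eta=1/4$. By Theorem \ref{thm:gs}(iii), we may apply Theorems \ref{thm:normal} and
\ref{thm:gs} again with $h+V-e(V)$ as the unperturbed density. All gaps in this second application
are at least $9\gamma/16>\gamma/2$, so the same function $w$ can be used. Hence, if $U$ is small
enough depending on $V$, then $Q(V+U)\subset Q(V)$. Moreover, for $i\in Q(V+U)$ and every $\mu>0$,
\begin{equation}\label{expand}
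\Bigl|\omega_i^{V+U}(A)-\omega_i^V(A)+i\,\omega_i^V\bigl(\delta_{\cG_{h+V}(U)}(A)\bigr)\Bigr|
\le C_{V,\mu}\|U\|_{\mu_1}^{4/3}\|A\|_\mu .
\end{equation}
In particular, $\cD_i=\{V\in\cU:i\in Q(V)\}$ is closed in $\cU$, and $V\mapsto\omega_i^V$ is continuous
from $\cD_i$ to the dual of each $\cA_\mu$.

\emph{(i).} For $V'\in\cD_i$ and $V\in\cU$, the variational principle gives
\begin{equation}\label{concave}
e(V)\le\omega_i^{V'}(h+V)=e(V')+\omega_i^{V'}(V-V').
\end{equation}
By \eqref{close}, the last term is at most $\omega_i(V-V')+\theta\|V-V'\|_{\mu_1}$, with
$\theta=C\epsilon$. Since $0\in\cD_i$, we can define
\[
e_i(V)=\inf_{V'\in\cD_i}\bigl\{e(V')+\omega_i(V-V')+2\theta\|V-V'\|_{\mu_1}\bigr\}.
\]
Then $e_i(V)\ge e(V)+\theta\operatorname{dist}(V,\cD_i)$, and $e_i=e$ on $\cD_i$. The function
$e_i-\omega_i$ is an infimum of $2\theta$-Lipschitz functions. Since the $\cD_i$ are closed and cover
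$\cU$, this proves (i).

\emph{(ii).} Put $\Xi(V)=V+\sum_i(e_i(V)-\omega_i(V))a_i$. For small $\epsilon$ the map $\Xi-\id$ has
Lipschitz constant at most $1/2$. So $\Xi$ is a bi-Lipschitz homeomorphism onto a neighborhood of
$\Xi(0)=0$, and $\omega_i(\Xi(V))=e_i(V)$. For small $t>0$, the preimage of $t\sum_{i\notin Q}a_i$ lies
in $\cM_Q$. Hence $\cM_Q$ is non-empty.

\emph{(iii).} Fix $V_0\in\cM_Q$ and $k\in Q$, and put $Q'=Q\setminus\{k\}$. Near $V_0$ we have
$Q(V)\subset Q$, so there $\cM_Q$ is given by the equations $e_j=e_k$, $j\in Q'$. Write
\[
V=V_0+y+\sum_{j\in Q'}t_ja_j,\qquad\text{where }\omega_j(y)=\omega_k(y)\text{ for }j\in Q'.
\]
By (i), $e_j(V)-e_k(V)$ equals $t_j$ plus a function with Lipschitz constant $O(\epsilon)$. By the
contraction principle, $\cM_Q$ is locally the graph of a Lipschitz function $t(y)$.

Let $V,V'\in\cM_Q$ and $i\in Q$. Using \eqref{concave} in both directions, we get
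\[
\omega_i^{V'}(V'-V)\le e(V')-e(V)\le\omega_i^V(V'-V).
\]
By continuity of $\omega_i^V$, it follows that
$(\omega_j^V-\omega_k^V)(V'-V)=o(\|V'-V\|_{\mu_1})$ as $V'\to V$. The matrix
$(\omega_j^V-\omega_k^V)(a_l)=\delta_{jl}+O(\epsilon)$, $j,l\in Q'$, is invertible. Therefore $t$ is
differentiable, the tangent space is as stated, and the derivative of $t$ is a smooth function of the
functionals $\omega_i^V$, $i\in Q$. In particular $t$ is $C^1$, and \eqref{expand} gives \eqref{flow}.

It remains to prove higher smoothness. Iterate the formula
\[
\tau_t^{g+U}-\tau^g_t=\int_0^t\tau_u^{g+U}\circ i\delta_U\circ\tau^g_{t-u}\,du .
\]
By Lemma \ref{lem:ql}, the terms and remainders of order $n$ are bounded, as maps from $\cA_{\mu_1}$ to
$\cA_\mu$ with $\mu<\mu_1$, by $C_n|t|^n\exp(C_n|t|^{1/3})\|U\|_{\mu_1}^n$. These bounds are integrable
against $|t\,w(t)|$. Hence $V\mapsto\cG_{h+V}$ is $C^\infty$ with values in the bounded maps between
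these spaces. Now suppose that $t$ is $C^n$, and that each $\omega_i^V$ is a $C^{n-1}$ function of $y$
with values in the dual of $\cA_\mu$, for every $\mu>0$. We have shown this for $n=1$. By
Lemma \ref{lem:ql}(i), the derivative \eqref{flow} is then $C^{n-1}$. So the $\omega_i^V$ are $C^n$,
and hence $t$ is $C^{n+1}$. The claim follows by induction.
\end{proof}

\subsection{Discrete symmetry breaking}

By a \emph{symmetry} of $h$ we mean a $*$-automorphism or $*$-antiautomorphism $\sigma$ of $\cA$ such
that $\psi\mapsto\psi\circ\sigma$ maps $\cS$ onto itself and $\sigma(h)\simeq h$. This includes on-site
symmetries, time reversal, lattice rotations and reflections, and translations within an enlarged unit
cell. A symmetry permutes the extreme minimizers $\omega_i$. For periodic perturbations of the infinite
system, the three types of symmetry breaking treated in \cite[Section 8]{NSY2} are then covered by
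one statement.

\begin{cor}
Suppose that finitely many symmetries $\sigma$ of $h$ generate a transitive action on the $\omega_i$.
If $V$ is small enough and $\sigma(V)\simeq V$ for each of them, then $Q(V)=\{1,\dots,N\}$.
\end{cor}

\begin{proof}
If $i\in Q(V)$, then $\omega_i^V\circ\sigma$ is an extreme minimizer for $h+V$, so it equals some
$\omega_j^V$. Evaluate on the observables $a_l$. By \eqref{close} and the density of $\cA_{\mu_0}$ in
$\cA$, for small $V$ this forces $\omega_j=\omega_i\circ\sigma$. So $Q(V)$ is a non-empty invariant
set.
\end{proof}

\section{Local topological quantum order and examples}\label{sec:examples}

\subsection{Frustration-free models}

Let $h\ge0$ be a local density, and let $\omega_1,\dots,\omega_N\in\cS$ be distinct pure states with
$\omega_i(h)=0$. Let $H_r$ be the sum of the translates of $h$ that are supported in $b(r)$, and let
$P_r$ be the projection onto its kernel.

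\begin{prop}\label{prop:FF}
Suppose that there are constants $c_1,C_1>0$, $\kappa\ge0$ and $q>\nu+\kappa+2$ such that for all
$r\in\mathbb N$ and all $A\in\cA_{b(r)}$,
\begin{align}
H_r&\ge c_1(1+r)^{-\kappa}(1-P_r),\label{localgap}\\
\|AP_{2r}\|&\le C_1\Bigl(\max_i\omega_i(A^*A)^{1/2}+(1+r)^{-q}\|A\|\Bigr).\label{ltqo}
\end{align}
Then \eqref{peierls} holds for every $\mu_0>0$, with $C_0$ depending only on these constants, $\nu$ and
$\mu_0$. If $\kappa=0$, then in addition each $\omega_i$ has gap $c_1$.
\end{prop}

Condition \eqref{ltqo} is a form of LTQO with $N$ phases. Suppose, as in \cite[Assumption 8.2]{NSY2},
that $P_{2r}$ is close to a sum of projections $P^i_{2r}$, and that $P^i_{2r}A^*AP^i_{2r}$ is close to
$\omega_i(A^*A)P^i_{2r}$. If the errors decay like a sufficiently high power of $r$, the triangle
inequality gives \eqref{ltqo}. The group action assumed in \cite{NSY2} is not needed.

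\begin{proof}
The first part adapts the form bound of \cite{MZ}. Let $W\in\cK$ with $\|W\|_{\mu_0}=1$. Since
$\|\pi_i(\Pi_rW)\Omega_i\|\le F_{\mu_0}(r)$, applying \eqref{ltqo} to $\Pi_rW$ gives
$\|WP_r\|\le C(1+r)^{-q}$. Put $P_0:=1$, and let $R_r=P_{r-1}-P_r$ for $r\ge1$. These are mutually
orthogonal projections, and $\|R_rWR_s\|\le C\max(r,s)^{-q}$. For $\psi\in\cS$, \eqref{localgap} gives
\[
\psi(R_r)\le\psi(1-P_r)\le Cr^{\nu+\kappa}\psi(h).
\]
Since $\|WP_r\|\to0$, the Cauchy-Schwarz inequality yields
\[
|\psi(W)|\le\sum_{r,s\ge1}\|R_rWR_s\|\,\psi(R_r)^{1/2}\psi(R_s)^{1/2}
\le C\psi(h)\sum_{r\ge1}r^{\nu+\kappa+1-q}.
\]
This proves \eqref{peierls}.

Now let $\kappa=0$. The projections $\pi_j(P_r)$ decrease to a projection $P$. A unit vector in the
range of $P$ defines a state $\varphi$, and $\varphi\le C_1^2\sum_i\omega_i$ by \eqref{ltqo}. So
$\varphi$ is a convex combination of the $\omega_i$. It is also a vector state in the irreducible
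representation $\pi_j$. Hence $\varphi=\omega_j$, and $P$ is the projection onto $\Omega_j$. For local
$A$ and large $r$ we have
\[
\omega_j(A^*\delta_h(A))=\omega_j(A^*H_rA)\ge c_1\,\omega_j(A^*(1-P_r)A).
\]
Letting $r\to\infty$ gives \eqref{gap}.
\end{proof}

Here are three classes of models to which Theorems \ref{thm:gs} and \ref{thm:gibbs} therefore apply.

\begin{enumerate}
\item \emph{Classical models.} Let $h$ be classical and of finite range, with finitely many periodic
ground configurations, and suppose that it satisfies the usual Peierls condition. After the unit cell
is enlarged, $\psi(h)\ge c\,\psi(h')$ for $\psi\in\cS$, where $h'$ is the indicator that the
configuration in $b(1)$ agrees with no ground configuration. Proposition \ref{prop:FF} applies to $h'$,
and Remark \ref{rem:peierls}(b) gives the assumption for $h$. This recovers the ground state phase
diagrams of quantum Pirogov-Sinai theory near such models.

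\item \emph{Matrix product states.} Any $N$ distinct pure translation invariant matrix product states
are the zero-energy states of a finite-range density with a uniform local gap \cite{Nach}. The
$N$-phase LTQO condition holds with exponential decay \cite[Section 8.5 and Appendix B]{NSY2}.

\item \emph{Coexisting topological orders.} Let $h^{(1)},\dots,h^{(N)}$ be supported in $b(R)$,
$R\ge1$. Suppose that each satisfies \eqref{localgap} and \eqref{ltqo} with a single phase and
$\kappa=0$. Quantum double models \cite{Cui} and Levin-Wen models \cite{QW} are examples. Take the
direct sum of the single-site spaces, so that each site carries a label in $\{1,\dots,N\}$. Let $h$ act
as $h^{(i)}$ if all labels in $b(R)$ equal $i$, and as the identity if they are not all equal. For
$r\ge R$, $H_r$ is the $i$-th local Hamiltonian on the subspace where all labels in $b(r)$ equal $i$,
and $H_r\ge1$ on the subspaces with non-constant labels. So Proposition \ref{prop:FF} applies. Any
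finite list of such topological orders thus meets at first order transitions that no weak periodic
perturbation can remove.
\end{enumerate}

\subsection{The quantum double model in an electric field}

Let $G$ be a finite group, and place a copy of $\mathbb C[G]$ on each edge of $\bZ^2$. We assign to each
site the two edges that leave it in the positive directions. Kitaev's model \cite{Kit} is built from
commuting projections $S_v$ and $B_p$. The first projects onto the states that are gauge invariant at
the vertex $v$, and the second onto trivial holonomy around the plaquette $p$. For an edge $\ell$, let
$E_\ell$ project onto the constant function on $G$, which is the state of zero electric field. The
$E_\ell$ commute with each other and with all $S_v$. If $\ell$ is an edge of $p$, then
$E_\ell B_pE_\ell=|G|^{-1}E_\ell$. For $t\in[0,1]$ consider the density
\[
f_t=(1-S_v)+t(1-B_p)+(1-t)(2-E_{\ell_1}-E_{\ell_2}),
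\]
where $v$, $p$, $\ell_1$ and $\ell_2$ belong to the origin.

We use the following theorem of \cite{Cui}. There are a state $\omega_1$ and an absolute constant $r_1$
such that $KAK=\omega_1(A)K$ for all $A\in\cA_{b(r)}$, where $K$ is the product of all $S_v$ and $B_p$
supported in $b(r+r_1)$. In particular $\omega_1$ is the only state in which all $S_v$ and $B_p$ equal
one, so it is pure and translation invariant. It is the topologically ordered, or deconfined, state.
The confined state $\omega_2$ is the product state in which all $E_\ell$ equal one.

A first order transition for large $q$ is known for the Euclidean $q$-state Potts gauge model, by
classical Pirogov-Sinai theory \cite{KLMR}. The next theorem concerns the quantum Hamiltonian, and the
group need not be abelian.

\begin{thm}\label{thm:gauge}
There are absolute constants $n_0,\gamma_1,C>0$ such that for every finite group with $|G|\ge n_0$
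there is a number $t_c$, with $|t_c-2/3|\le C|G|^{-1/2}$, for which the following hold.
\begin{enumerate}
\item[(i)] For $t\ne t_c$, the density $f_t$ has exactly one periodic ground state. It is
automorphically equivalent to $\omega_1$ if $t>t_c$, and to $\omega_2$ if $t<t_c$.
\item[(ii)] For $t=t_c$ there are exactly two pure periodic ground states, one of each kind. Their
expectations of $B_p$ differ by at least $1-C|G|^{-1/2}$.
\item[(iii)] For all $t\in[0,1]$, these pure ground states have gap $\gamma_1$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $\zeta=|G|^{-1/2}$, and fix $\mu_0=1$ and $\mu_1=2$. All constants in this proof are independent of
$G$.

\emph{A frustration-free model with both phases.} For a finite non-empty set $X$ of plaquettes, let
$B_X=\prod_{p\in X}B_p$, and let $E_X$ be the product of the $E_\ell$ over all edges of these
plaquettes. Let $J_X$ be the projection onto the sum of the ranges of $B_X$ and $E_X$. Suppose that a
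plaquette of $X$ and a plaquette of $Y$ have an edge in common, which includes the case $X=Y$. Then
$\|B_XE_Y\|\le\zeta$ and $\|E_XB_Y\|\le\zeta$. So the non-zero spectrum of $B_X+E_X$ lies in
$[1-\zeta,1+\zeta]$, and $\|J_X-B_X-E_X\|\le\zeta$. Multiplying out, we find
\[
\|J_XJ_Y-J_{X\cup Y}\|\le6\zeta .
\]
Assume $48\zeta\le1$. Since $J_{X\cup Y}\le J_X,J_Y$, it follows that $J_{X\cup Y}$ is the projection
onto the intersection of the ranges of $J_X$ and $J_Y$.

Put $k_p=1-J_{\{p\}}$. If $p\ne p'$ share an edge, the two-projection inequality
\cite[Lemma 6.3]{FNW} gives $k_pk_{p'}+k_{p'}k_p\ge-6\zeta(k_p+k_{p'})$. Otherwise $k_p$ and $k_{p'}$
act on disjoint sets of edges. Each plaquette has four neighbors, so $K_X=\sum_{p\in X}k_p$ satisfies
$K_X^2\ge(1-24\zeta)K_X\ge K_X/2$. For a rectangle $X$, the kernel of $K_X$ is the range of $J_X$.

The $S_v$ commute with all these operators. Hence the density $h'=(1-S_v)+k_p$ satisfies
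\eqref{localgap} with $\kappa=0$ and $c_1=1/2$. Its kernel projection in $b(2r)$ is $P_{2r}=SJ_X$,
where $X$ is a rectangle and $S$ is the corresponding product of the $S_v$. Since
$P_{2r}\le2(SB_X+E_X)$, the theorem quoted above gives
\[
\|AP_{2r}\|^2\le2\omega_1(A^*A)+2\omega_2(A^*A)\qquad(A\in\cA_{b(r)})
\]
once $r$ exceeds an absolute constant. This implies \eqref{ltqo}. By Proposition \ref{prop:FF}, $h'$
satisfies Assumption \ref{ass} with the phases $\omega_1$ and $\omega_2$. We may take
$a_1=(B_p-\zeta^2)/(1-\zeta^2)$ and $a_2=1-a_1$.

\emph{Comparison with $f_t$.} Let $n_p=\sum_{\ell\subset p}(1-E_\ell)$ and $y_p=n_p-4B_p$, and put
$\tilde y_p=k_py_pk_p=k_pn_pk_p$. Since $n_p\ge1-E_{\{p\}}$, we have $k_p\le\tilde y_p\le4k_p$. Also
$\|y_p\|\le4$, $\|y_pB_p\|\le4\zeta$ and $\|y_pE_{\{p\}}\|\le4\zeta$. Hence
$\|y_pJ_{\{p\}}\|\le12\zeta$, and so $\|y_p-\tilde y_p\|\le24\zeta$. Each edge belongs to two
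plaquettes. Up to constants and terms $A-T_x(A)$, which do not change the derivation, $f_t$ therefore
equals each of
\begin{equation}\label{twoforms}
(1-S_v)+\frac{1-t}2\,y_p+(3t-2)(1-B_p),\qquad
(1-S_v)+\frac t4\,y_p+\frac{2-3t}4\,n_p .
\end{equation}

\emph{Near $t=2/3$.} The density $h=(1-S_v)+\tilde y_p/6$ lies between $h'/6$ and $h'$. By
Remark \ref{rem:peierls}(b), it satisfies Assumption \ref{ass} with both phases. The first expression
in \eqref{twoforms} is $h+V_t$, where
\[
V_t=\tfrac16(y_p-\tilde y_p)+\bigl(t-\tfrac23\bigr)\bigl(3(1-B_p)-\tfrac12y_p\bigr).
\]
We have $\|V_t\|_{\mu_1}\le C(\zeta+|t-2/3|)$ and $(\omega_2-\omega_1)(\partial_tV_t)=3+O(\zeta)$. Fix
$\epsilon$ small, then $\rho>0$ with $C\rho<\epsilon/2$, and let $\zeta$ be small. By
Theorem \ref{thm:gibbs}(i), the function $e_2(V_t)-e_1(V_t)$ is continuous and increases at a rate of at
least $2$ on $|t-2/3|\le\rho$. It is $O(\zeta)$ at $t=2/3$. So it has exactly one zero $t_c$ in this
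interval, and $t_c=2/3+O(\zeta)$. Theorem \ref{thm:gs} now gives all the claims for
$|t-2/3|\le\rho$. The size of the jump follows from \eqref{close}, because
$\|V_{t_c}\|_{\mu_1}=O(\zeta)$.

\emph{Away from $t=2/3$.} Replace $y_p$ by $\tilde y_p$ in \eqref{twoforms}, which is a change of order
$\zeta$. For $t\ge2/3+\rho$, the first expression then has expectation zero in $\omega_1$ and is at
least $(1-S_v)+3\rho(1-B_p)$. For $t\le2/3-\rho$, the second has expectation zero in $\omega_2$ and is
at least $3\rho\,n_p/4$. Both lower bounds are sums of commuting projections with positive
coefficients, and they satisfy Proposition \ref{prop:FF} with a single phase and $\kappa=0$. By
Remark \ref{rem:peierls}(b), the modified densities satisfy Assumption \ref{ass} with $N=1$, with
constants depending only on $\rho$. For small $\zeta$, Theorem \ref{thm:gs} applies and completes the
proof.
\end{proof}

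By Theorems \ref{thm:gs}(iii) and \ref{thm:gibbs}, this transition persists under every further
sufficiently small translation invariant perturbation in $\cA_{\mu_1}$, whether or not it is gauge
invariant.

\appendix

\section{Estimating transformations of densities}\label{app}

We prove Lemma \ref{lem:ql}. The proof of (ii) splits the interaction according to range, as in
\cite{MKN}. We use three elementary facts. For fixed $m\ge0$, for $R\ge0$, for large $r$, and for
$1\le a\le\log^7r$,
\begin{gather}
\sum_{k>R}(1+k)^mF_\mu(k)\le C(1+R)^{m+1}F_\mu(R),\label{A1}\\
r^mF_\mu(r/a)\le F_\mu(r)\exp(C\log^{3/2}r),\label{A2}\\
F_\mu(r)\exp(C\log^{3/2}r)\le\Theta(\Delta)F_{\mu-\Delta}(r).\label{A3}
\end{gather}
The first follows from $F_\mu(k)/F_\mu(R)\le\bigl((1+R)/(1+k)\bigr)^{2\mu\log(1+R)}$ for $k\ge R$. The
second follows from $\log^2(1+r)-\log^2(1+r/a)\le2\log(1+r)\log a$. The third follows from
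$\sup_{u\ge0}(Cu^{3/2}-\Delta u^2)\le C'\Delta^{-3}$.

By \eqref{A2} and \eqref{A3}, it suffices to bound the operator norm and to prove tail bounds of order
$r^mF_\mu(r/a)$ for large $r$. For $A\in\cA_\mu$ write $A_0=\Pi_0A$ and $A_k=(\Pi_k-\Pi_{k-1})A$, so that
$\|A_k\|\le CF_\mu(k)\|A\|_\mu$.

\begin{proof}[Proof of Lemma \ref{lem:ql}]
(i) The commutator $[T_x(g_k),A_l]$ vanishes unless $|x|_\infty\le k+l$, and it is supported in
$b(l+2k)$. The sum of the norms of all these terms is at most
\[
C\|g\|_\mu\|A\|_\mu\sum_{k,l}(1+k+l)^\nu F_\mu(k)F_\mu(l)\le C\|g\|_\mu\|A\|_\mu .
\]
A term that is not supported in $b(r)$ has $k>r/3$ or $l>r/3$. By \eqref{A1}, such terms contribute at
most $Cr^{\nu+1}F_\mu(r/3)\|g\|_\mu\|A\|_\mu$.

(ii) Let $\|A\|_\mu=1$ and let $r$ be large. If $|t|>\log^6r$, then
\[
\|(\id-\Pi_r)\tau^g_t(A)\|\le2\le2F_\mu(r)e^{C|t|^{1/3}},
\]
which is the required bound.

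Now let $|t|\le\log^6r$. Put $R=r/\log^7r$, $g'=\Pi_Rg$ and $A'=\Pi_{r/2}A$. The interaction with terms
$T_x(g_k)$, $k\le R$, has range at most $2R$. Consider the $F$-function
$u\mapsto e^{-u/R}(1+u)^{-\nu-1}$. Its convolution constant is bounded uniformly in $R$, and the norm of
the interaction with respect to it is at most $CM$. The Lieb-Robinson bound \cite[Theorem 2.3]{NSY2}
then gives
\[
\|[\tau^{g'}_t(A'),B]\|\le Cr^\nu\exp\bigl(C|t|-(u-r/2)/R\bigr)\|B\|
\]
for $u\ge r$ and all local $B$ supported outside $b(u)$. Since $\Pi_u$ is an average over conjugations
by unitaries outside $b(u)$, it follows that
\begin{equation}\label{A4}
\|(\id-\Pi_u)\tau^{g'}_t(A')\|\le Cr^\nu\exp\bigl(C\log^6r-(u-r/2)/R\bigr),\qquad u\ge r .
\end{equation}
For $u=r$ the exponent is $C\log^6r-\frac12\log^7r$, so the right side is at most $F_\mu(r)$.

Write $A''=\tau^{g'}_t(A')$ as $\Pi_rA''$ plus shells $A''_u$, $u>r$. By \eqref{A4}, we have
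$\sum_{u>r}u^\nu\|A''_u\|\le C$. Counting terms as in (i) and using \eqref{A1}, we obtain
\[
\|\delta_{g-g'}(A'')\|\le Cr^\nu\sum_{k>R}k^\nu F_\mu(k)\le Cr^{2\nu+1}F_\mu(R).
\]
This holds at all intermediate times. By Duhamel's formula,
\[
\|\tau^g_t(A')-\tau^{g'}_t(A')\|\le Cr^{2\nu+2}F_\mu(R).
\]
Together with $\|A-A'\|\le F_\mu(r/2)$ and \eqref{A4}, this gives
$\|(\id-\Pi_r)\tau^g_t(A)\|\le Cr^{2\nu+2}F_\mu(R)$, as required.

A product of dynamics is the evolution generated by a time-dependent density. The Lieb-Robinson bound
and Duhamel's formula hold for it in the same form, so the same proof applies. None of the constants
depends on the dimension of the spins.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMNS} S. Bachmann, S. Michalakis, B. Nachtergaele, and R. Sims, \emph{Automorphic equivalence
within gapped phases of quantum lattice systems}, Commun. Math. Phys. \textbf{309} (2012), 835--871.

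\bibitem{BKU} C. Borgs, R. Koteck\'y, and D. Ueltschi, \emph{Low temperature phase diagrams for quantum
perturbations of classical spin systems}, Commun. Math. Phys. \textbf{181} (1996), 409--446.

\bibitem{BKR} O. Bratteli, A. Kishimoto, and D. W. Robinson, \emph{Ground states of quantum spin
systems}, Commun. Math. Phys. \textbf{64} (1978), 41--48.

\bibitem{BR} O. Bratteli and D. W. Robinson, \emph{Operator algebras and quantum statistical mechanics},
vols. 1 and 2, 2nd ed., Springer, 1987 and 1997.

\bibitem{BH} S. Bravyi and M. B. Hastings, \emph{A short proof of stability of topological order under
local perturbations}, Commun. Math. Phys. \textbf{307} (2011), 609--627.

\bibitem{BHM} S. Bravyi, M. B. Hastings, and S. Michalakis, \emph{Topological quantum order: stability
under local perturbations}, J. Math. Phys. \textbf{51} (2010), 093512.

\bibitem{Cui} S. X. Cui, D. Ding, X. Han, G. Penington, D. Ranard, B. C. Rayhaun, and Z. Shangnan,
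\emph{Kitaev's quantum double model as an error correcting code}, Quantum \textbf{4} (2020), 331.

\bibitem{DFF} N. Datta, R. Fern\'andez, and J. Fr\"ohlich, \emph{Low-temperature phase diagrams of
quantum lattice systems. I}, J. Stat. Phys. \textbf{84} (1996), 455--534.

\bibitem{DFFR} N. Datta, R. Fern\'andez, J. Fr\"ohlich, and L. Rey-Bellet, \emph{Low-temperature phase
diagrams of quantum lattice systems. II}, Helv. Phys. Acta \textbf{69} (1996), 752--820.

\bibitem{FNW} M. Fannes, B. Nachtergaele, and R. F. Werner, \emph{Finitely correlated states on quantum
spin chains}, Commun. Math. Phys. \textbf{144} (1992), 443--490.

\bibitem{Has} M. B. Hastings, \emph{Lieb-Schultz-Mattis in higher dimensions}, Phys. Rev. B \textbf{69}
(2004), 104431.

\bibitem{HW} M. B. Hastings and X.-G. Wen, \emph{Quasiadiabatic continuation of quantum states: the
stability of topological ground-state degeneracy and emergent gauge invariance}, Phys. Rev. B
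\textbf{72} (2005), 045141.

\bibitem{KT} T. Kennedy and H. Tasaki, \emph{Hidden symmetry breaking and the Haldane phase in $S=1$
quantum spin chains}, Commun. Math. Phys. \textbf{147} (1992), 431--484.

\bibitem{Kit} A. Yu. Kitaev, \emph{Fault-tolerant quantum computation by anyons}, Ann. Phys.
\textbf{303} (2003), 2--30.

\bibitem{KLMR} R. Koteck\'y, L. Laanait, A. Messager, and J. Ruiz, \emph{The $q$-state Potts model in the
standard Pirogov-Sinai theory: surface tensions and Wilson loops}, J. Stat. Phys. \textbf{58} (1990),
199--248.

\bibitem{MKN} T. Matsuta, T. Koma, and S. Nakamura, \emph{Improving the Lieb-Robinson bound for
long-range interactions}, Ann. Henri Poincar\'e \textbf{18} (2017), 519--528.

\bibitem{MZ} S. Michalakis and J. P. Zwolak, \emph{Stability of frustration-free Hamiltonians}, Commun.
Math. Phys. \textbf{322} (2013), 277--302.

\bibitem{Nach} B. Nachtergaele, \emph{The spectral gap for some spin chains with discrete symmetry
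breaking}, Commun. Math. Phys. \textbf{175} (1996), 565--606.

\bibitem{NSY1} B. Nachtergaele, R. Sims, and A. Young, \emph{Quasi-locality bounds for quantum lattice
systems. I}, J. Math. Phys. \textbf{60} (2019), 061101.

\bibitem{NSY2} B. Nachtergaele, R. Sims, and A. Young, \emph{Quasi-locality bounds for quantum lattice
systems. Part II. Perturbations of frustration-free spin models with gapped ground states},
arXiv:2010.15337.

\bibitem{NSY3} B. Nachtergaele, R. Sims, and A. Young, \emph{Stability of the bulk gap for
frustration-free topologically ordered quantum lattice systems}, arXiv:2102.07209.

\bibitem{Pech} E. A. Pechersky, \emph{The Peierls condition (or GPS condition) is not always satisfied},
Selecta Math. Soviet. \textbf{3} (1983/84), 87--91.

\bibitem{PS} S. A. Pirogov and Ya. G. Sinai, \emph{Phase diagrams of classical lattice systems}, Theor.
Math. Phys. \textbf{25} (1975), 1185--1192, and \textbf{26} (1976), 39--49.

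\bibitem{QW} Y. Qiu and Z. Wang, \emph{Ground subspaces of topological phases of matter as error
correcting codes}, Ann. Phys. \textbf{422} (2020), 168318.

\bibitem{Yar} D. A. Yarotsky, \emph{Ground states in relatively bounded quantum perturbations of
classical lattice systems}, Commun. Math. Phys. \textbf{261} (2006), 799--819.

\bibitem{YL1} C. Yin and A. Lucas, \emph{Prethermalization and the local robustness of gapped systems},
Phys. Rev. Lett. \textbf{131} (2023), 050402.

\bibitem{YL2} C. Yin and A. Lucas, \emph{Robust symmetry breaking in gapless quantum magnets},
arXiv:2603.13212.

\bibitem{Zah} M. Zahradn\'{\i}k, \emph{An alternate version of Pirogov-Sinai theory}, Commun. Math. Phys.
\textbf{93} (1984), 559--581.

\end{thebibliography}

\end{document}
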